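\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\bE{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Weak uniqueness]{Weak uniqueness for diffusions with piecewise continuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60J60, 60H10, 35J15, 35R05}
\keywords{martingale problem, weak uniqueness, discontinuous coefficients, non-divergence form equations}

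\begin{abstract}
We prove that the martingale problem for a uniformly elliptic operator $a^{ij}(x)D_{ij}$ in $\bR^d$ is well posed when the coefficients are piecewise continuous, or piecewise VMO, and the interfaces lie locally in finitely many $C^1$ hypersurfaces. The dimension is arbitrary, and so is the way in which the interfaces meet. This extends the theorem of Bass and Pardoux on coefficients that are constant on polyhedra. We also show that uniqueness holds whenever, at every point outside a countable set, the coefficients have a blow-up limit for which it holds. In particular, it holds for all semialgebraic coefficients, for coefficients with countably many discontinuities, and in $\bR^3$ whenever the blow-up limits exist.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

The subject of this paper is uniqueness in law for the It\^o equation
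\begin{equation}\label{sde}
dX_t=\sqrt{2a(X_t)}\,dW_t,\qquad X_0=x\in\bR^d,
\end{equation}
where the symmetric matrix $a$ is bounded and uniformly positive definite, but discontinuous. Equivalently, we ask whether the martingale problem for $L_a=a^{ij}D_{ij}$ is well posed.

Solutions exist for every measurable $a$ \cite{Kry80}. They are unique in law if $a$ is continuous, by the theorem of Stroock and Varadhan \cite{SV}, and if $d\le2$, by the theorem of Krylov \cite{Kry69}. For $d\ge3$, Nadirashvili \cite{Na97} showed that uniqueness can fail; see also Safonov \cite{Sa99}. The question is therefore which discontinuities can be allowed.

One group of results rests on $W^2_p$ estimates with large $p$. It covers VMO coefficients \cite{CFL}, and coefficients that are measurable in one direction and VMO in the others \cite{KK07,Kry09}. Uniqueness for coefficients that jump across one hyperplane was proved by Gao \cite{Gao}. A second group concerns small sets of discontinuity. Cerutti, Escauriaza, and Fabes \cite{CEF} allowed a countable set with one cluster point, Krylov \cite{Kry92} a set with countable closure, and Safonov \cite{Sa94} a closed set of small Hausdorff dimension. Certain discontinuities along rays and lines were treated in \cite{Kry04}.

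For several interfaces meeting along edges and at corners, the basic result is that of Bass and Pardoux \cite{BP87} from 1987. They proved uniqueness when $\bR^d$ is divided into finitely many polyhedra and $a$ is \emph{constant} on each of them. One would like to replace constant by continuous, and flat faces by curved ones. To the best of our knowledge, this has remained open in general for $d\ge3$. The usual way of freezing the coefficients needs an estimate of $D^2u$ for the frozen operator, and here that estimate is false. For each $p\neq2$ the $W^2_p$ estimate fails for some matrix that is constant on the quadrants of the plane \cite{DK14}. For coefficients homogeneous of degree zero in $\bR^3$, the H\"older exponent of solutions can be arbitrarily small \cite{Sa87}.

We settle this problem in all dimensions (Theorem \ref{thm piece}). The interfaces need only be $C^1$, no transversality is assumed, and the pieces may be VMO. The same method gives a general principle (Theorem \ref{thm tangent}): if the limit
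\[
\lim_{r\to0}a(z+r\,\cdot)
\]
exists in measure for every $z$ outside a countable set, and uniqueness holds for each of these limits, then it holds for $a$. By iteration, uniqueness follows from the mere existence of such limits up to order $d-2$ (Theorem \ref{thm iterated}).

Our starting point is an idea used by Dong and Zhang \cite{DZ} for the conormal problem for higher-order parabolic systems; see also \cite{DKr10} for an earlier scaling argument of this kind. They estimate derivatives along the boundary by differentiating the equation. A rescaling then shows that the remaining, purely normal derivative is governed by a problem in the normal variable, up to tangential terms. In that problem it satisfies a Dirichlet condition.

We apply this splitting along each stratum of the set of discontinuity. In codimension one it can be used as it stands, and it bounds $D^2u$ for the frozen operator (Lemma \ref{lem c11}). Along a stratum $V$ of codimension at least two, we apply it to rates of decay instead of derivatives. Tangential differences are of lower order under rescaling. Hence the slowest rate of decay $r^\lambda$ of solutions of the frozen equation is attained by a solution $U$ that depends on the normal variables only (Lemma \ref{lem mode}). In particular, $U$ satisfies the Dirichlet condition on $V$. Since the complement of $V$ is connected, $|U|$ is a strict subsolution there. It follows that positive solutions outside $V$ decay no faster than $r^\mu$, for some $\mu<\lambda$.

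The gap between $\mu$ and $\lambda$ replaces the missing $W_p^2$ estimate, and it survives perturbations of the coefficients that are small in measure. If uniqueness fails, there are two Markov processes solving \eqref{sde}, and harmonic functions $u$ and $\tilde u$ for them such that $u-\tilde u$ has a strict local maximum. Baire's theorem lets us work near one stratum. There the two rates give incompatible upper and lower bounds for $u-\tilde u$.

We use several other known ideas. A compact operator associated with dilations and an induction on the dimension appear in \cite{BP87}. The removal of one point is known from \cite{CEF,Kry92}. In codimensions zero and one we localize to a closed set Caffarelli's proof of the $W^2_p$ estimate \cite{Ca89,CC}, and combine it with Aleksandrov's contact set argument. The use of blow-ups to gain symmetries is Federer's dimension reduction.

Section \ref{sec main} contains the notation and the statements. In Section \ref{sec aux} we reduce uniqueness to the absence of strict maxima. Section \ref{sec one} treats coefficients close to functions of one variable, and Section \ref{sec hom} treats coefficients close to homogeneous ones. The theorems are proved in Sections \ref{sec proof1} and \ref{sec proof2}.

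\section{Main results}\label{sec main}

Let $d\ge2$ and $\delta\in(0,1)$. We write $B_r(z)$ for the open ball, $B_r=B_r(0)$, and $(f)_B$ for the average of $f$ over $B$. The letters $N$ and $c$ denote positive constants that may change from line to line.

Let $\bS_\delta$ be the set of symmetric $d\times d$ matrices with eigenvalues in $[\delta,\delta^{-1}]$, and let $\cA$ be the set of Borel maps $a:\bR^d\to\bS_\delta$. Let $X$ be the coordinate process on $C([0,\infty);\bR^d)$. For $a\in\cA$, we denote by $\cM(a,x)$ the set of probability measures under which $X_0=x$ and
\[
\phi(X_t)-\int_0^tL_a\phi(X_s)\,ds
\]
is a martingale for every $\phi\in C_0^\infty(\bR^d)$. These are the laws of the weak solutions of \eqref{sde}. We call $a$ \emph{well posed} if $\cM(a,x)$ has exactly one element for every $x$. By \eqref{krylov} below, changing $a$ on a null set does not change $\cM(a,x)$, so we identify matrices that agree almost everywhere.

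We say that $f$ is \emph{VMO at $z$} if $(|f-(f)_{B_r(z)}|)_{B_r(z)}\to0$ as $r\to0$. Our first result is about piecewise regular coefficients.

\begin{theorem}\label{thm piece}
Let $\Sigma\subset\bR^d$ be closed. Suppose that every point has an open neighborhood $\mathcal O$ such that
\[
\Sigma\cap\mathcal O\subset\{\phi_1=0\}\cup\dots\cup\{\phi_n=0\}
\]
for finitely many $\phi_i\in C^1(\mathcal O)$ with nonvanishing gradients. Let $a\in\cA$. Suppose that on each component $\Omega$ of $\bR^d\setminus\Sigma$ the matrix $a$ coincides with some $a_\Omega\in\cA$ that is VMO at every point. Then $a$ is well posed.
\end{theorem}

By Tietze's theorem, the hypothesis on $a$ holds if each restriction $a|_\Omega$ extends continuously to $\overline\Omega$.

To state the freezing principle, set $a_{z,r}(x)=a(z+rx)$. If $a_{z,r}$ converges in $L_{1,loc}$ as $r\to0$, its limit $b$ is called the \emph{tangent} of $a$ at $z$. A tangent is \emph{homogeneous}, that is, $b(r\,\cdot)=b$ for all $r>0$. We measure the distance from $a$ to functions of one variable by
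\[
a^\#(z,r)=\inf_{e,\bar a}\frac1{|B_r|}\int_{B_r(z)}|a(x)-\bar a(e\cdot x)|\,dx,
\]
where $e$ ranges over unit vectors and $\bar a$ over smooth maps $\bR\to\bS_\delta$. Allowing measurable $\bar a$ gives the same number. The function $a^\#(\cdot,r)$ is continuous.

\begin{theorem}\label{thm tangent}
Let $a\in\cA$. Suppose that for every $z$ outside a countable set, either $a$ has a well-posed tangent at $z$, or $a^\#(z,r)\to0$ as $r\to0$. Then $a$ is well posed.
\end{theorem}

No uniformity in $z$ is required. The countable set cannot be replaced by a null set when $d\ge3$. Indeed, every $a\in\cA$, including the example in \cite{Na97}, has a constant tangent almost everywhere.

The next theorem has no uniqueness assumption among its hypotheses. Put $\cT_0=\cA$. Let $\cT_{j+1}$ be the set of $a\in\cA$ which have a tangent belonging to $\cT_j$ at all but countably many points.

\begin{theorem}\label{thm iterated}
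Every $a\in\cT_{d-2}$ is well posed.
\end{theorem}

\begin{corollary}\label{cor}
A matrix $a\in\cA$ is well posed in each of the following cases.

(i) It is continuous, or only approximately continuous, at every point outside a countable set.

(ii) The dimension is three, and $a$ has a tangent at every point outside a countable set.

(iii) It has the form $a(x)=\Phi\big(x,g_1(\Xi_1(x)),\dots,g_n(\Xi_n(x))\big)$. Here $\Phi:\bR^{d+n}\to\bS_\delta$ is continuous and the $\Xi_i$ are $C^1$ diffeomorphisms of $\bR^d$. Each $g_i$ is either the indicator of a closed convex set, or a bounded function definable in an o-minimal structure on the real field.

In particular, every semialgebraic $a\in\cA$ is well posed.
\end{corollary}

All these results come from one criterion. A \emph{model} is a pair $(b,V)$ in which $V$ is a linear subspace of codimension at least two, and $b\in\cA$ is well posed, homogeneous, and invariant under translations by $V$. Let $\rho_0>0$, and let $\rho$ be a function on the set of models with values in $(0,1)$.

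\begin{assumption}[$\rho_0,\rho$]\label{assump}
The space $\bR^d$ is a countable union of closed sets $F$, each of which has one of the following properties.

(F0) $F$ is a single point.

(F1) There is $r_0>0$ such that $a^\#(z,r)\le\rho_0$ for all $z\in F$ and $r\le r_0$.

(F2) For every $z\in F$ there is $r_0>0$ such that, for every $r\le r_0$, some model $(b,V)$ satisfies
\[
(|a_{z,r}-b|)_{B_1}\le\rho(b,V),\qquad
\sup_{y\in F\cap B_r(z)}\dist(y-z,V)\le\rho(b,V)\,r.
\]
\end{assumption}

\begin{theorem}\label{thm crit}
One can choose $\rho_0$ and the function $\rho$, depending only on $d$ and $\delta$, so that every $a\in\cA$ satisfying Assumption \ref{assump} $(\rho_0,\rho)$ is well posed.
\end{theorem}

\begin{remark}
By Girsanov's theorem, the results remain true if a bounded measurable drift is added to \eqref{sde}. We do not treat coefficients depending on time. The results do not contain the theorem of \cite{Sa94}. Nor do they decide the case of a matrix that is continuous outside a line and oscillates arbitrarily near it.
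\end{remark}

\section{Some auxiliary results}\label{sec aux}

Let $\tau_O$ be the first exit time of $X$ from an open set $O$. A \emph{selection} for $a$ is a Borel, strong Markov family $\bP=(P_x)_{x\in\bR^d}$ with $P_x\in\cM(a,x)$. We use the following classical facts.

\smallskip
(P1) If $O$ is a ball of radius $R$, $x\in O$, and $P\in\cM(a,x)$, then
\begin{equation}\label{krylov}
\bE^P\int_0^{\tau_O}|f(X_t)|\,dt\le N(d,\delta)R\,\|f\|_{L_d(O)}.
\end{equation}

(P2) Suppose that $a_n\to a$ in $L_{1,loc}$, where $a_n,a\in\cA$, and let $P_n\in\cM(a_n,x)$. Then $\{P_n\}$ is tight and its limit points belong to $\cM(a,x)$.

(P3) Every $a\in\cA$ has a selection. If it has only one, then it is well posed.

(P4) In dimension two, every $a\in\cA$ is well posed.
\smallskip

For (P1) and (P2) see \cite[Chapter 2]{Kry80}. Fact (P3) is Krylov's selection theorem; see \cite{Kry73} and \cite[Chapter 12]{SV}. For (P4) see \cite{Kry69} and \cite[Chapter 7]{SV}.

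Fix a selection $\bP$. For a bounded open set $O$, put
\[
H_Og(x)=\bE_xg(X_{\tau_O}),\qquad G_Of(x)=\bE_x\int_0^{\tau_O}f(X_t)\,dt.
\]
If $\phi$ is $C^2$ near $\overline O$, It\^o's formula gives
\begin{equation}\label{ito}
\phi=H_O\phi-G_OL_a\phi\quad\text{in }O.
\end{equation}
In particular, for $x\in O=B_R(z)$,
\begin{equation}\label{exit}
\bE_x|X_{\tau_O}-x|^2=2G_O(\tr a)(x)=R^2-|x-z|^2.
\end{equation}

A locally bounded Borel function $u$ on an open set $\Omega$ is called \emph{$\bP$-harmonic} if $u=H_Ou$ in $O$ for every open $O\Subset\Omega$. Such functions form a linear space which contains the affine functions and is closed under locally uniform limits.

By the strong Markov property, $H_Og$ is harmonic in $O$ for bounded Borel $g$. If $O$ is a ball and $g\in C(\partial O)$, then $H_Og$ takes the boundary values $g$ continuously, by \eqref{exit}. Harmonicity is a local property, as one sees by stopping $X$ at its successive exits from small balls intersected with $O$. Finally, $u(z+r\,\cdot)$ is harmonic for the rescaled selection, which is a selection for $a_{z,r}$.

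For a continuous function $u$, set
\[
\beta_u(x,r)=r^{-2}\min_{\ell\text{ affine}}\ \sup_{B_r(x)}|u-\ell|.
\]
The first lemma collects known estimates in the form in which we need them.

\begin{lemma}\label{lem known}
There are $\gamma_0,\sigma\in(0,1)$ and $N$, depending only on $d$ and $\delta$, such that the following holds.

(i) If $u$ is bounded and $\bP$-harmonic in $B_{2r}$, then
\[
|u(x)-u(y)|\le N(|x-y|/r)^{\gamma_0}\sup_{B_{2r}}|u|\quad\text{for }x,y\in B_r.
\]
If also $u\ge0$, then $\sup_{B_r}u\le N\inf_{B_r}u$.

(ii) Let $O\supset\overline{B}_2$ be a ball, and let $f$ and $g$ be bounded Borel functions on $\overline O$ with $g=H_Og+G_Of$ in $O$. Then for $t>0$,
\[
\big|\{x\in B_1:\sup_{r\le1}\beta_g(x,r)>t\}\big|
\le Nt^{-\sigma}\big(\sup_O|g|+\|f\|_{L_d(O)}\big)^\sigma .
\]

(iii) A $\bP$-harmonic function $u$ has a second-order Taylor expansion at almost every point, and its coefficients satisfy $a^{ij}D_{ij}u=0$ almost everywhere.
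\end{lemma}

\begin{proof}
The H\"older estimate is the standard consequence of the Krylov--Safonov lower bound for the probability of hitting a set of positive measure \cite{KS79}.

Let $g$ be as in (ii). In every ball $B\Subset O$ we have $g=H_Bg+G_Bf$. The first term is continuous, and the second is uniformly small if $B$ is small. Hence $g$ is continuous. If $f$ is continuous, then \eqref{ito}, applied to test functions, shows that
\[
\min_{A\in\bS_\delta}A^{ij}D_{ij}g\le-f\le\max_{A\in\bS_\delta}A^{ij}D_{ij}g
\]
in the viscosity sense. The Harnack inequality is now \cite[Theorem 4.3]{CC}. For continuous $f$, assertion (ii) is Lin's estimate \cite{Lin} in the form proved in \cite[Section 7.1]{CC}, where the set of points without tangent paraboloids of opening $t$ from above and below is estimated.

For general $f$, take continuous $f_n\to f$ in $L_d(O)$. By \eqref{krylov}, $H_Og+G_Of_n\to g$ uniformly, and (ii) follows from Fatou's lemma.

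By (ii), for almost every $x$ there is an affine $\ell$ with $u(y)-\ell(y)=O(|y-x|^2)$. By a theorem of Calder\'on and Zygmund \cite{CZ61}, at almost every $x$ we then have $u(y)=q(y)+o(|y-x|^2)$ with a quadratic polynomial $q$; see also \cite[Section 3]{CCKS}. Suppose that such an $x$ is a Lebesgue point of $a$, and let $O=B_r(x)$. Then \eqref{ito} and \eqref{krylov} give
\[
0=H_Oq(x)-q(x)+o(r^2)=a^{ij}(x)D_{ij}q\;\bE_x\tau_O+o(r^2).
\]
Since $\bE_x\tau_O\ge cr^2$ by \eqref{exit}, we obtain (iii).
\end{proof}

The Harnack inequality implies the strong maximum principle. If $b$ is well posed, it has only one selection $(P^b_x)$, and we speak of \emph{$b$-harmonic} functions.

\begin{lemma}\label{lem stable}
Let $b$ be well posed, let $a_n\to b$ in $L_1(B_1)$ with $a_n\in\cA$, and let $\bP^n$ be a selection for $a_n$. Suppose that $u_n$ is $\bP^n$-harmonic in an open set $\Omega\subset B_1$ and $u_n\to u$ locally uniformly. Then $u$ is $b$-harmonic in $\Omega$.
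\end{lemma}

\begin{proof}
Let $x\in B_R(z)\Subset\Omega$. Define $\hat a_n=a_n$ in $B_1$ and $\hat a_n=b$ elsewhere. Follow $P^n_x$ up to time $\tau_{B_1}$, and continue with a selection for $\hat a_n$. This gives an element of $\cM(\hat a_n,x)$; see \cite[Section 6.1]{SV}. By (P2), these measures converge to $P^b_x$.

The map $s\mapsto\tau_{B_s(z)}$ is nondecreasing and left continuous. Thus, for all but countably many $s\in(|x-z|,R)$, the exit position from $B_s(z)$ is a $P_x^b$-almost surely continuous function of the path. For these $s$ we pass to the limit in the mean value identity for $u_n$ and get $u(x)=\bE^b_xu(X_{\tau_{B_s(z)}})$. Letting $s\nearrow R$, we see that $u$ is $b$-harmonic in $B_R(z)$, and hence in $\Omega$.
\end{proof}

Now let $\bP$ and $\tilde\bP$ be two selections for the same $a$. We call $z$ a \emph{peak} if, near $z$, there are a $\bP$-harmonic $u$ and a $\tilde\bP$-harmonic $\tilde u$ such that $u-\tilde u$ has a strict local maximum at $z$. We always normalize them by $u(z)=\tilde u(z)=0$. The closure of the set of peaks is denoted by $Z$.

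\begin{lemma}\label{lem peak}
(i) On open subsets of $\bR^d\setminus Z$, the selections $\bP$ and $\tilde\bP$ have the same harmonic functions.

(ii) If $Z$ is empty, then $\bP=\tilde\bP$.
\end{lemma}

\begin{proof}
(i) Let $O$ be a ball disjoint from $Z$, let $g\in C(\partial O)$, and put $w=H_Og-\tilde H_Og$. Then $w\in C(\overline O)$ and $w=0$ on $\partial O$. Suppose that $w$ is positive somewhere. For small $p\in\bR^d$, the maximum of $w+p\cdot x$ over $\overline O$ is attained only inside $O$. This maximum is a convex function of $p$, and every maximum point is a subgradient of it. So the maximum point is unique for almost every $p$. It is then a peak in $O$, which is impossible. The same applies to $-g$. Hence $H_O=\tilde H_O$, and (i) follows because harmonicity is local.

(ii) Fix a ball $O$, a point $x\in O$, and $\varepsilon>0$. Let $\tau_0=0$. Let $\tau_{n+1}$ be the first exit time after $\tau_n$ from the ball with center $X_{\tau_n}$ and radius $\min\{\varepsilon,\frac12\dist(X_{\tau_n},\partial O)\}$. Then $\tau_n\nearrow\tau_O$ by the continuity of paths. By the proof of (i), the chain $(X_{\tau_n})$ has the same law under $P_x$ and $\tilde P_x$. For $f\in C(\overline O)$,
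\[
\bE_x\sum_nf(X_{\tau_n})|X_{\tau_{n+1}}-X_{\tau_n}|^2
=2\bE_x\sum_nf(X_{\tau_n})\int_{\tau_n}^{\tau_{n+1}}\tr a(X_t)\,dt,
\]
and the right-hand side tends to $2G_O(f\tr a)(x)$ as $\varepsilon\to0$. Thus the finite measures $f\mapsto G_O(f\tr a)(x)$ and $f\mapsto\tilde G_O(f\tr a)(x)$ coincide. It follows that $G_O=\tilde G_O$ on bounded Borel functions.

By the Markov property,
\[
G_O^{n+1}f(x)=\int_0^\infty\frac{t^n}{n!}\,\bE_x[f(X_t);t<\tau_O]\,dt.
\]
As $G_O$ is bounded in the supremum norm, these numbers determine the Laplace transform of $t\mapsto\bE_x[f(X_t);t<\tau_O]$ in a neighborhood of zero. For bounded continuous $f$ this function is right continuous, so it is the same for both selections. Letting $O$ increase to $\bR^d$, we find that $\bP$ and $\tilde\bP$ have the same transition function.
\end{proof}

The next statement is a form of one-point uniqueness \cite{CEF,Kry92}.

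\begin{proposition}\label{prop point}
The set $Z$ has no isolated points.
\end{proposition}

\begin{proof}
Suppose that $0$ is isolated in $Z$. Then it is a peak. For some $R>0$, the function $v=\tilde u-u$ is positive in $B_R\setminus\{0\}$, and it is $\bP$-harmonic there by Lemma \ref{lem peak}.

For $r<R$, let $m(r)$ and $M(r)$ be the minimum and the maximum of $u/v$ on $\partial B_r$. Since $u(0)=v(0)=0$, the maximum principle in the punctured ball gives
\[
m(r)v\le u\le M(r)v\quad\text{in }B_r.
\]
Thus $m$ is monotone and has a finite limit $m_0$ as $r\to0$. Apply the Harnack inequality to $u-m(r)v$ and to $v$ along the connected set $\partial B_{r/2}$. This gives
\[
M(r/2)-m(r)\le N\big(m(r/2)-m(r)\big)\to0.
\]
Hence $u/v\to m_0$ at the origin. If $m_0\ne0$, then $u$ has a strict local extremum there. If $m_0=0$, then $\tilde u=u+v$ has one. Both conclusions contradict the mean value property.
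\end{proof}

\section{Estimates for coefficients close to functions of one variable}\label{sec one}

In this section $x=(x',x_d)$, and constants depend only on $d$ and $\delta$ unless we say otherwise. The first lemma also follows from \cite{KK07}. We prove it by the scheme of \cite[Section 5]{DZ}.

\begin{lemma}\label{lem c11}
Let $\bar a=\bar a(x_d)\in\cA$ be smooth, and let $h$ be a bounded smooth solution of $L_{\bar a}h=0$ in $B_1$. Then $\sup_{B_{1/2}}|D^2h|\le N\sup_{B_1}|h|$.
\end{lemma}

\begin{proof}
Assume that $|h|\le1$. Difference quotients of $h$ in $x'$ satisfy the same equation. Applying the H\"older estimate to them repeatedly, as in \cite[Section 5.3]{CC}, we get $|D_{x'}^jh|\le N$ in $B_{7/8}$ for $j\le3$.

Let $p=2d$, $\phi\in C_0^\infty(\bR^d)$, and $s\ge1$. The Calder\'on--Zygmund inequality for $\phi(x',x_d/s)$ gives
\[
\|D_{x'}D_d\phi\|_{L_p}\le Ns^{-1}\|D_d^2\phi\|_{L_p}+Ns\|D_{x'}^2\phi\|_{L_p}.
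\]
On the other hand, $|D_d^2\phi|\le N|L_{\bar a}\phi|+N|D_{x'}D\phi|$. Taking $s$ large, we obtain
\[
\|D^2\phi\|_{L_p}\le N\|L_{\bar a}\phi\|_{L_p}+N\|D^2_{x'}\phi\|_{L_p}.
\]
The usual localization by cutoff functions and interpolation, applied to the solution $D_{x'}h$, now gives
\[
\|D_{x'}h\|_{W^2_p(B_{3/4})}\le N\|D_{x'}^3h\|_{L_p(B_{7/8})}+N\|D_{x'}h\|_{L_p(B_{7/8})}\le N.
\]
So $|D_{x'}Dh|\le N$ in $B_{1/2}$ by the Sobolev embedding. The equation then bounds $D_d^2h$.
\end{proof}

The next two lemmas follow Caffarelli's argument \cite{Ca89}. The difference is that we have information on $a$ only in balls that come close to a given closed set.

\begin{lemma}\label{lem density}
There is $N_1=N_1(d,\delta)\ge1$ with the following property. For every $\varepsilon>0$ there is $\rho_1=\rho_1(d,\delta,\varepsilon)>0$ such that, if $a^\#(0,4)\le\rho_1$, $u$ is harmonic in $B_4$ for a selection for $a$, and $|u|\le1$, then
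\[
\big|\{x\in B_1:\sup_{r\le1}\beta_u(x,r)>N_1\}\big|\le\varepsilon.
\]
\end{lemma}

\begin{proof}
After a rotation, there is a smooth $\bar a=\bar a(x_d)\in\cA$ with $(|a-\bar a|)_{B_4}\le2\rho_1$. Let $h$ be the classical solution of $L_{\bar a}h=0$ in $B_3$ with $h=u$ on $\partial B_3$.

Let $s\in(0,1/2]$ and $O=B_{3-s}$. By Lemma \ref{lem c11}, we have $|D^2h|\le Ns^{-2}$ in $O$. In particular, $\beta_h(x,r)\le N_1-1$ for $x\in B_1$ and $r\le1$, with a suitable $N_1(d,\delta)$. The function $f=L_ah=(a-\bar a)^{ij}D_{ij}h$ satisfies
\[
\|f\|_{L_d(O)}\le Ns^{-2}\rho_1^{1/d}.
\]
The H\"older estimate for $u$ on $\overline B_3$, together with \eqref{exit} for $\bar a$, gives $|u-h|\le Ns^{\gamma_0/2}$ on $\partial O$. By \eqref{ito}, the difference $g=u-h$ satisfies $g=H_Og+G_Of$. Using \eqref{krylov}, we get
\[
\sup_O|g|+\|f\|_{L_d(O)}\le N\big(s^{\gamma_0/2}+s^{-2}\rho_1^{1/d}\big).
\]
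Choose first $s$ and then $\rho_1$ small. Since $\beta_u\le\beta_h+\beta_g$, the assertion follows from Lemma \ref{lem known} (ii) with $t=1$.
\end{proof}

\begin{lemma}\label{lem theta}
There is $\rho_0=\rho_0(d,\delta)>0$ such that the following holds. Let $F\subset\overline B_1$ be closed and nonempty, and suppose that $a^\#(z,r)\le\rho_0$ for $z\in F$ and $r\le2$. Let $u$ be harmonic near $\overline B_3$ for a selection for $a$. Define
\[
\Theta_u(x)=\sup\{\beta_u(x,r):\dist(x,F)<r\le1\}
\]
if $\dist(x,F)<1$, and $\Theta_u(x)=0$ otherwise. Then $\Theta_u\in L_d(\bR^d)$.
\end{lemma}

\begin{proof}
Put $\Lambda=80N_1$ and $\rho_0=2^{-d}\rho_1(d,\delta,\varepsilon)$, where $\varepsilon$ is chosen below. Let $t>400\sup_{B_3}|u|$. Then $\beta_u(x,r)<t$ for $x\in B_2$ and $1/20\le r\le1$.

Suppose that $\Theta_u(x)>\Lambda t$. Let $r_x$ be the largest $r\le1$ for which $\beta_u(x,r)\ge5t$. Then
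\[
\dist(x,F)<r_x<1/20,\qquad\beta_u(x,r)\le5t\quad\text{for }r_x\le r\le1.
\]
For $y\in B_{r_x}(x)$ we have $\dist(y,F)<2r_x$ and $\beta_u(y,2r_x)\ge\frac14\beta_u(x,r_x)>t$. Therefore
\begin{equation}\label{incl}
B_{r_x}(x)\subset\{\Theta_u>t\}.
\end{equation}

Put $s=5r_x$. The ball $B_{4s}(x)$ lies in a ball of radius $21r_x$ centered on $F$, so $a^\#(x,4s)\le\rho_1$. There is also an affine $\ell$ with $|u-\ell|\le80ts^2$ in $B_{4s}(x)$. By Lemma \ref{lem density} and scaling,
\[
\big|\{y\in B_s(x):\sup_{r\le s}\beta_u(y,r)>\Lambda t\}\big|\le\varepsilon s^d.
\]
For $y\in B_s(x)$ and $s\le r\le1/2$, we have $\beta_u(y,r)\le4\beta_u(x,2r)\le20t$. For $1/2\le r\le1$, we have $\beta_u(y,r)<t$. Hence
\[
|\{\Theta_u>\Lambda t\}\cap B_{5r_x}(x)|\le\varepsilon(5r_x)^d.
\]
By \eqref{incl} and the Vitali covering lemma,
\[
|\{\Theta_u>\Lambda t\}|\le N(d)\varepsilon\,|\{\Theta_u>t\}|.
\]
We choose $\varepsilon$ so that $N(d)\varepsilon=\Lambda^{-d}/2$ and iterate. Since $\Theta_u$ vanishes outside $B_2$, it belongs to $L_d$.
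\end{proof}

From now on, $\rho_0$ is the constant in Lemma \ref{lem theta}.

\begin{proposition}\label{prop flat}
Let $F$ be a closed set satisfying {\rm(F1)}. There is no peak $z$ such that $Z\cap B_R(z)\subset F$ for some $R>0$.
\end{proposition}

\begin{proof}
Suppose that there is one. After a translation and a dilation, we may assume that $z=0$, $r_0\ge2$, and $Z\cap\overline B_1\subset F$. We may also assume that $u$ and $\tilde u$ are harmonic near $\overline B_3$ and that $u-\tilde u<0$ on $\partial B_1$. Replace $F$ by $F\cap\overline B_1$.

Choose $\eta>0$ such that $u-\tilde u<-2\eta$ on $\partial B_1$, and put
\[
w=u-\tilde u+\eta|x|^2,\qquad\Theta=\Theta_u+\Theta_{\tilde u}+\eta.
\]
By Lemma \ref{lem theta}, $\Theta\in L_d(B_1)$. Let $\Gamma$ be the set of points at which $w-p\cdot x$ attains its maximum over $\overline B_1$ for some $|p|\le\eta$. It is a compact subset of $B_1$.

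In $B_1\setminus F$ the function $u-\tilde u$ is $\bP$-harmonic. By \eqref{exit}, $w-p\cdot x$ has no local maximum there. Hence $\Gamma\subset F$.

We claim that $|\Gamma|>0$. For small $r$, take a maximal $r$-separated set $\{z_i\}\subset\Gamma$. The balls $B_r(z_i)$ cover $\Gamma$ and have bounded overlap, and $B_{2r}(z_i)\subset B_1$. Let $\ell_i$ be a best affine approximation of $w$ on $B_{2r}(z_i)$. If $w-p\cdot x$ is maximal at $y\in B_r(z_i)$, then for every unit vector $e$,
\[
r\,p\cdot e\ge w(y+re)-w(y)\ge r\,D\ell_i\cdot e-8r^2\beta_w(z_i,2r).
\]
Thus $|p-D\ell_i|\le8r\beta_w(z_i,2r)$. Moreover, since $z_i\in F$, for every $x\in B_r(z_i)$ we have
\[
\beta_w(z_i,2r)\le\tfrac94\beta_w(x,3r)\le\tfrac94\Theta(x).
\]
Every $p$ with $|p|\le\eta$ occurs for some $i$. Therefore
\[
|B_\eta|\le N\sum_ir^d\beta_w(z_i,2r)^d\le N\int_{\{\dist(x,\Gamma)<r\}}\Theta^d\,dx.
\]
Letting $r\to0$ proves the claim.

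By Lemma \ref{lem known} (iii), there is a point of $\Gamma$ at which $u$ and $\tilde u$ have second-order expansions and $a^{ij}D_{ij}u=a^{ij}D_{ij}\tilde u=0$. At this point $D^2w\le0$, whereas $a^{ij}D_{ij}w=2\eta\tr a>0$. This is a contradiction.
\end{proof}

\section{Estimates for coefficients close to homogeneous ones}\label{sec hom}

\subsection{Homogeneous coefficients}
Fix a model $(b,V)$. In this section $x=x'+x''$ with $x'\in V$ and $x''\perp V$, and constants may depend on the model. Since $b$ is well posed, dilations and translations by $V$ preserve the class of $b$-harmonic functions.

The following lemma carries out the reduction to the normal variables.

\begin{lemma}\label{lem mode}
There are $\lambda\in(0,1]$, a complex number $\kappa$ with $|\kappa|=2^{-\lambda}$, and a complex-valued $b$-harmonic function $U\not\equiv0$ on $\bR^d$ such that
\begin{equation}\label{mode}
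U(x/2)=\kappa U(x),\qquad U(x)=U(x'').
\end{equation}
Moreover, for every $\gamma<\lambda$ there is $N$ such that every bounded real $b$-harmonic function $u$ in $B_1$ satisfies
\begin{equation}\label{decay}
\osc_{B_\theta}u\le N\theta^\gamma\osc_{B_1}u,\qquad0<\theta\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cH$ be the Banach space of bounded complex $b$-harmonic functions in $B_1$ that vanish at $0$, with the supremum norm. Define $Tu(x)=u(x/2)$. By Lemma \ref{lem known} (i), $T$ is compact on $\cH$ and $\|T^j\|\le N2^{-j\gamma_0}$. Linear functions are eigenfunctions with eigenvalue $1/2$. So the spectral radius of $T$ equals $2^{-\lambda}$ for some $\lambda\in[\gamma_0,1]$. The spectral radius formula gives \eqref{decay}.

If $\lambda=1$, take for $U$ a nonzero linear function of $x''$. Now let $\lambda<1$. By compactness, $T$ has an eigenfunction $U$ whose eigenvalue $\kappa$ has modulus $2^{-\lambda}$. The first identity in \eqref{mode} extends $U$ to a $b$-harmonic function on $\bR^d$, and $|U(x)|\le N|x|^\lambda$.

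Fix $y\in V$ and write $\Delta_yf=f(\cdot+y)-f$. Suppose that $f$ is $b$-harmonic in $\bR^d$ and $\sup_{B_R}|f|=O(R^s)$ as $R\to\infty$. Then $\Delta_yf$ is also $b$-harmonic, and the H\"older estimate at scale $R$ gives $\sup_{B_R}|\Delta_yf|=O(R^{s-\gamma_0})$. It follows that $\Delta_y^jU=0$ once $j\gamma_0>\lambda$. So $n\mapsto U(x+ny)$ is a polynomial on the integers. It grows sublinearly, and hence is constant. This proves the second identity in \eqref{mode}.
\end{proof}

By \eqref{mode}, $|U(x)|\le N|x''|^\lambda$. In particular, $U$ vanishes on $V$. We use it to build a barrier whose degree is smaller than $\lambda$. Let
\[
A=\{y:1/2<|y''|<4,\ |y'|<1\}.
\]
This set is connected because $V$ has codimension at least two. For $x\notin V$, let $j$ be the integer with $2^j\le|x''|<2^{j+1}$, and put $A(x)=x'+2^jA$. Then $x\in A(x)$, the closure of $A(x)$ does not meet $V$, and
\begin{equation}\label{size}
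|y-x|\le7\cdot2^j\le7|x|\quad\text{for }y\in\overline{A(x)}.
\end{equation}

\begin{lemma}\label{lem barrier}
There are $\mu\in(0,\lambda)$ and $\Psi\in C(\bR^d)$ such that $\Psi(2x)=2^\mu\Psi(x)$, $\Psi$ is positive somewhere, $\Psi<0$ on $V\setminus\{0\}$, and
\begin{equation}\label{strict}
H_{A(x)}\Psi(x)>\Psi(x)\quad\text{for all }x\notin V.
\end{equation}
\end{lemma}

\begin{proof}
In $A$ we have $|U|=|H_AU|\le H_A|U|$. We first show that the inequality is strict at every point.

Suppose that equality holds at $x_0\in A$. Multiplying $U$ by a constant of modulus one, we may assume that $U(x_0)\ge0$. The harmonic function $H_A|U|-\operatorname{Re}U$ is nonnegative in $A$ and vanishes at $x_0$. Since $A$ is connected, it vanishes identically. So $|U|\le\operatorname{Re}U$, that is, $U$ is real and nonnegative in $A$.

By \eqref{mode}, $U(x)\ne0$ at some point with $x'=0$ and $1<|x''|\le2$. Both $x$ and $x/2$ lie in $A$, so $\kappa>0$. Using \eqref{mode} again, we find that $U\ge0$ in all of $\bR^d$. As $U(0)=0$, the Harnack inequality gives $U\equiv0$, a contradiction.

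By continuity, there is $c_0>0$ such that $H_A|U|-|U|\ge2c_0$ on the compact set $S=\{x'=0,\ 1\le|x''|\le2\}$. For $\mu\in(0,\lambda)$, let
\[
\psi(x)=|x''|^{\mu-\lambda}|U(x)|,
\]
extended continuously by zero to $V$. As $\mu\nearrow\lambda$, we have $\psi\to|U|$ uniformly on $\overline A$. Fix $\mu$ so close to $\lambda$ that $H_A\psi-\psi\ge c_0$ on $S$. By translation and dilation,
\[
H_{A(x)}\psi(x)\ge\psi(x)+c_02^{j\mu}\quad\text{for }x\notin V.
\]
By \eqref{size} and $\mu<1$, we have $|y|^\mu\le|x|^\mu+7\cdot2^{j\mu}$ on $\overline{A(x)}$. Therefore $\Psi=\psi-c_1|x|^\mu$ has all the required properties if $c_1\in(0,c_0/7)$ is small enough.
\end{proof}

Fix a compact set $K\subset B_1\setminus V$ with $|K|>|B_1|/2$. The barrier gives a lower bound of Hopf type.

\begin{lemma}\label{lem hopf}
There is $c>0$ such that every nonnegative $b$-harmonic function $v$ in $B_1\setminus V$ satisfies
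\[
\min_{\theta K}v\ge c\,\theta^\mu\max_Kv,\qquad\theta=2^{-j},\quad j=1,2,\dots.
\]
\end{lemma}

\begin{proof}
We may assume that $\max_Kv=1$. The set $\{\Psi\ge0\}\cap\{1/16\le|x|\le1/2\}$ is a compact subset of the connected open set $B_1\setminus V$. By the Harnack inequality, there is $c_2>0$, independent of $v$, such that
\[
c_2\Psi\le v\quad\text{on }\{1/16\le|x|\le1/2\}\setminus V.
\]

Suppose that the supremum $M$ of $c_2\Psi-v$ over $\overline B_{1/2}\setminus V$ is positive. Since $v\ge0$ and $\Psi\le0$ on $V$, a maximizing sequence stays away from $V$. So $M$ is attained at some $x\notin V$, and necessarily $|x|<1/16$. By \eqref{size}, $\overline{A(x)}\subset B_{1/2}\setminus V$. Now \eqref{strict} gives
\[
M\ge H_{A(x)}(c_2\Psi-v)(x)>c_2\Psi(x)-v(x)=M,
\]
which is absurd. Hence $v\ge c_2\Psi$ in $B_{1/2}\setminus V$.

Fix $x_*\in B_{1/2}$ with $\Psi(x_*)>0$. Then $v(\theta x_*)\ge c_2\theta^\mu\Psi(x_*)$. It remains to apply the Harnack inequality to $v(\theta\,\cdot)$ on $K\cup\{x_*\}$.
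\end{proof}

\subsection{Perturbed coefficients}
We now transfer the gap between $\mu$ and $\lambda$ to nearby coefficients.

\begin{lemma}\label{lem step}
For every model $(b,V)$ there are $\theta,\rho\in(0,1)$ and $q>0$ with the following property. Let $a\in\cA$ satisfy $(|a-b|)_{B_1}\le\rho$, and let $\bP$ be any selection for $a$.

(i) If $u$ is bounded and $\bP$-harmonic in $B_1$, then $\osc_{B_\theta}u\le q\osc_{B_1}u$.

(ii) The set $\Omega_\rho=B_1\cap\{|x''|>\rho\}$ contains $K\cup\theta K$. If $v\ge0$ is $\bP$-harmonic in $\Omega_\rho$, then $\min_{\theta K}v\ge2q\max_Kv$.
\end{lemma}

\begin{proof}
Fix $\gamma\in(\mu,\lambda)$. Let $N$ and $c$ be the constants in \eqref{decay} and Lemma \ref{lem hopf}. Choose $\theta=2^{-j}$ so small that $4N\theta^\gamma<c\theta^\mu$, and put $q=2N\theta^\gamma$. We show that (i) and (ii) hold for all small $\rho$.

Suppose that (i) fails along a sequence $\rho_n\to0$. Normalize the corresponding functions by $u_n(0)=0$ and $\osc_{B_1}u_n=1$. By Lemmas \ref{lem known} and \ref{lem stable}, a subsequence converges locally uniformly to a $b$-harmonic $u$ with $\osc_{B_1}u\le1$ and $\osc_{B_\theta}u\ge q$. This contradicts \eqref{decay}.

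Suppose that (ii) fails along a sequence $\rho_n\to0$. Normalize by $\max_Kv_n=1$. By the Harnack inequality, on each compact subset of $B_1\setminus V$ the functions $v_n$ are uniformly bounded for large $n$. By the same two lemmas, a subsequence converges locally uniformly to a $b$-harmonic $v\ge0$ in $B_1\setminus V$. It satisfies $\max_Kv=1$ and $\min_{\theta K}v\le2q<c\theta^\mu$. This contradicts Lemma \ref{lem hopf}.
\end{proof}

From now on, $\rho(b,V)$ is the number $\rho$ in Lemma \ref{lem step}.

\begin{proposition}\label{prop cone}
Let $F$ be a closed set satisfying {\rm(F2)}. There is no peak $z$ such that $Z\cap B_R(z)\subset F$ for some $R>0$.
\end{proposition}

\begin{proof}
Suppose that $z=0$ is such a peak, and let $v=\tilde u-u$. We decrease $R$ so that $R\le r_0$, the functions $u$ and $\tilde u$ are bounded and harmonic in $B_R$, and $v>0$ in $B_R\setminus\{0\}$. For $r\le R$, define
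\[
m(r)=\sup\big\{t:|\{v\ge t\}\cap B_r|\ge|B_r|/2\big\},\qquad
\omega(r)=\osc_{B_r}u+\osc_{B_r}\tilde u.
\]
Since $v$ is positive off the origin and $v(0)=0$,
\begin{equation}\label{ratio}
0<m(r)\le\omega(r).
\end{equation}

Fix $r\le R$. Take the model $(b,V)$ given by (F2) for this radius, and the corresponding $K$, $\theta$, $q$, and $\rho$. The set $r\Omega_\rho$ does not meet $F$, so it does not meet $Z$. By Lemma \ref{lem peak}, $v$ is $\bP$-harmonic there. Since $|K|>|B_1|/2$, Lemma \ref{lem step} (ii) gives
\[
m(\theta r)\ge\min_{\theta rK}v\ge2q\max_{rK}v\ge2q\,m(r).
\]
Lemma \ref{lem step} (i), applied to each of the two selections, gives $\omega(\theta r)\le q\,\omega(r)$.

Thus for every $r\le R$ there is a smaller radius at which $m/\omega$ is at least twice as large. Repeating this step, we contradict \eqref{ratio}.
\end{proof}

\section{Proofs of Theorems \ref{thm crit} and \ref{thm tangent}}\label{sec proof1}

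\begin{proof}[Proof of Theorem \ref{thm crit}]
Let $\bP$ and $\tilde\bP$ be selections for $a$, and suppose that $Z\neq\emptyset$. The closed set $Z$ is covered by the countably many closed sets in Assumption \ref{assump}. By Baire's theorem, one of them, say $F$, contains a nonempty relatively open subset of $Z$. Peaks are dense in $Z$, so there are a peak $z$ and $R>0$ such that $Z\cap B_R(z)\subset F$.

This contradicts Proposition \ref{prop point}, \ref{prop flat}, or \ref{prop cone}, according as $F$ satisfies (F0), (F1), or (F2). Hence $Z=\emptyset$, and $\bP=\tilde\bP$ by Lemma \ref{lem peak}. By (P3), $a$ is well posed.
\end{proof}

We shall use twice the following observation. The sets
\begin{equation}\label{flat sets}
F_n=\{z:a^\#(z,r)\le\rho_0\text{ for all }r\le1/n\},\qquad n=1,2,\dots,
\end{equation}
are closed and satisfy (F1). They cover all points at which $a^\#(z,r)\to0$.

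For a homogeneous $b$, let $V_b=\{y:b(\cdot+y)=b\}$. This is an additive group invariant under dilations, and hence a linear subspace.

\begin{lemma}\label{lem split}
Let $b\in\cA$ be homogeneous and $y\in\bR^d$.

(i) If $b$ has a tangent $b'$ at $y$, then $y\in V_{b'}$.

(ii) If $b(\cdot+y)=b$ almost everywhere in $B_1$, then $y\in V_b$.
\end{lemma}

\begin{proof}
By homogeneity, $b_{y,r}(\cdot+y)=b_{y,r/(1+r)}$. Letting $r\to0$ gives (i). Under the hypothesis of (ii), the tangent of $b$ at $y$ exists and equals $b$. So (ii) follows from (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tangent}]
We verify Assumption \ref{assump}. The exceptional points are countably many sets of type (F0). If $a$ has a tangent $b$ at $z$ and $V_b$ has codimension at most one, then $a^\#(z,r)\to0$. In view of \eqref{flat sets}, it remains to cover the points whose tangent belongs to
\[
\cB=\{b\in\cA:b\text{ is homogeneous and well posed},\ \operatorname{codim}V_b\ge2\}.
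\]

Let $b\in\cB$ and $\rho=\rho(b,V_b)$. The function
\[
I(y)=(|b(\cdot+y)-b|)_{B_1}
\]
is continuous. It is positive outside $V_b$ by Lemma \ref{lem split}. So we can choose $\rho_b\in(0,\rho]$ such that
\[
I(y)>(2^d+1)\rho_b\quad\text{whenever }|y|\le1\text{ and }\dist(y,V_b)\ge\rho.
\]
Consider the closed sets
\[
F_{b,n}=\{z:(|a_{z,r}-b|)_{B_1}\le\rho_b\text{ for all }r\le1/n\}.
\]
Suppose that $z$ and $z+ry$ belong to $F_{b,n}$, where $|y|<1$ and $r\le1/(2n)$. Since $a_{z+ry,r}=a_{z,r}(\cdot+y)$ and $b$ is homogeneous,
\[
I(y)\le2^d(|a_{z,2r}-b|)_{B_1}+(|a_{z+ry,r}-b|)_{B_1}\le(2^d+1)\rho_b.
\]
Hence $\dist(y,V_b)<\rho$. This shows that $F_{b,n}$ satisfies (F2) with the model $(b,V_b)$.

The set $\cB$ is separable in the metric $(|b-b'|)_{B_1}$. So it is covered by countably many open balls with centers $b_i\in\cB$ and radii $\rho_{b_i}$. Every point whose tangent lies in $\cB$ then belongs to some $F_{b_i,n}$. Theorem \ref{thm crit} now applies.
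\end{proof}

\section{Proofs of Theorems \ref{thm iterated} and \ref{thm piece}}\label{sec proof2}

Suppose that $a$ depends only on $\hat x=(x_1,\dots,x_{d-1})$. We call the matrix $\hat a=(a^{ij})_{i,j<d}$, regarded as a function on $\bR^{d-1}$, the \emph{reduction} of $a$. The following fact is known; compare \cite{BP87}.

\begin{lemma}\label{lem product}
If $\hat a$ is well posed, then so is $a$.
\end{lemma}

\begin{proof}
Under $P\in\cM(a,x)$ we have $X_t=x+\int_0^t\sqrt{2a}(\hat X_s)\,dW_s$, where $W$ is a $d$-dimensional Wiener process. The first $d-1$ components form a closed equation for $\hat X$, and uniqueness in law holds for this equation. By Cherny's theorem \cite{Ch}, uniqueness in law for an It\^o equation implies uniqueness of the joint law of the solution and the driving Wiener process. Thus the law of $(\hat X,W)$ is determined, and so is that of $X$.
\end{proof}

\begin{lemma}\label{lem three}
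If $d=3$, every homogeneous $b\in\cA$ is well posed.
\end{lemma}

\begin{proof}
We choose a representative of $b$ that is constant on rays. Take two selections for $b$. We show that no $z\ne0$ is a peak. Then $Z=\emptyset$ by Proposition \ref{prop point}, and the assertion follows from Lemma \ref{lem peak} and (P3).

After a rotation, $z$ lies on the positive $x_3$-axis. Introduce the coordinates
\[
y=(x_1/x_3,\ x_2/x_3,\ \log x_3).
\]
Then $x_3D_{x_i}=D_{y_i}$ for $i=1,2$, and $x_3D_{x_3}=D_{y_3}-y_1D_{y_1}-y_2D_{y_2}$. Hence
\[
x_3^2L_b=c^{ij}(y_1,y_2)D_{y_iy_j}+c^i(y_1,y_2)D_{y_i}.
\]
For $y_1^2+y_2^2\le1$, the coefficients are bounded and $(c^{ij})$ is uniformly elliptic. Replace the operator by the Laplacian elsewhere. The martingale problem for the resulting operator is well posed by (P4), Lemma \ref{lem product}, and Girsanov's theorem. Therefore so is the problem stopped on leaving an open set; see \cite[Sections 6.1 and 10.1]{SV}.

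Let $O$ be a small ball centered at $z$, and let $P\in\cM(b,z)$. After the time change with clock $\int_0^t(X^3_s)^{-2}ds$, the process $y(X_{t\wedge\tau_O})$ solves this stopped problem. A time change does not affect the exit position. Hence the law of $X_{\tau_O}$ is the same under $P_z$ and $\tilde P_z$. If $u$ and $\tilde u$ are harmonic near $\overline O$ for the two selections, we get $(u-\tilde u)(z)=H_O(u-\tilde u)(z)$. So $z$ is not a peak.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm iterated}]
For $d=2$ this is (P4). For $d\ge3$, by Theorem \ref{thm tangent} it suffices to show that every homogeneous $b\in\cT_{d-3}$ is well posed. We use induction on $d$. The case $d=3$ is Lemma \ref{lem three}.

Let $d\ge4$. At all but countably many $y\ne0$, the matrix $b$ has a tangent $b'\in\cT_{d-4}$. By Lemma \ref{lem split}, $b'$ is invariant along $y$. After a rotation, it depends only on $\hat x$.

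Taking tangents commutes with reduction. By induction on $j$, the reduction of a matrix in $\cT_j$ therefore belongs to the class $\cT_j$ in $\bR^{d-1}$. So the reduction of $b'$ is homogeneous and belongs to $\cT_{(d-1)-3}$. It is well posed by the induction hypothesis, and then $b'$ is well posed by Lemma \ref{lem product}. Theorem \ref{thm tangent}, with the origin among the exceptional points, shows that $b$ is well posed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (i), $a^\#(z,r)\to0$ outside a countable set, so Theorem \ref{thm tangent} applies. Case (ii) is Theorem \ref{thm iterated} with $d=3$.

Consider (iii). If $g$ is bounded and definable, then $\lim_{r\searrow0}g(z+rx)$ exists for all $z$ and $x$, by the monotonicity theorem \cite[Chapter 3]{vdD}. The limit is a definable function of $x$. If $g$ is the indicator of a closed convex set, its tangent at $z$ is zero or the indicator of a closed convex cone. If $\Xi$ is a $C^1$ diffeomorphism and $g'$ is the tangent of $g$ at $\Xi(z)$, then $g\circ\Xi$ has the tangent $g'\circ D\Xi(z)$ at $z$.

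Thus a matrix of the form in (iii) has a tangent at every point, and the tangent is again of this form. So it belongs to $\cT_j$ for every $j$, and Theorem \ref{thm iterated} applies. For a semialgebraic $a$, take for the $g_i$ its entries and for $\Phi$ the nearest point projection onto $\bS_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm piece}]
We verify Assumption \ref{assump}. Countably many of the neighborhoods $\mathcal O$ cover $\bR^d$, so it suffices to cover one of them. For $I\subset\{1,\dots,n\}$, let
\[
S_I=\{z\in\mathcal O:\phi_i(z)=0\text{ if and only if }i\in I\}.
\]
For $z\in S_I$, let
\[
V_z=\{x:D\phi_i(z)\cdot x=0\text{ for all }i\in I\}.
\]

Fix $z\in S_I$. The hyperplanes $\{D\phi_i(z)\cdot x=0\}$, $i\in I$, divide $\bR^d$ into finitely many open convex cones. Let $C$ be one of them, and let $C'\subset C$ be compact and convex. For small $r_1$, the connected set $\{z+rx:x\in C',\ 0<r\le r_1\}$ does not meet $\Sigma$. So it lies in one component $\Omega$ of $\bR^d\setminus\Sigma$. This component does not depend on $C'$, because any two such sets $C'$ lie in a third.

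Since $a_\Omega$ is VMO at $z$, every sequence $r_j\to0$ has a subsequence along which
\begin{equation}\label{sublimit}
a_{z,r_j}\to b\quad\text{in }L_1(B_1),
\end{equation}
where $b\in\cA$ is constant on each cone $C$. This matrix is homogeneous and invariant under translations by $V_z$. It is well posed by Corollary \ref{cor}, or by \cite{BP87}.

If $V_z$ has codimension at most one, then \eqref{sublimit} shows that $a^\#(z,r)\to0$. Such points are covered by the sets \eqref{flat sets}.

The points at which $V_z$ has codimension at least two form a relatively open subset of the locally closed set $S_I$. This subset is therefore a countable union of compact sets. Let $F$ be one of them, and let $z\in F$. Since $\phi_i=0$ on $F$ for $i\in I$,
\begin{equation}\label{close}
\sup_{y\in F\cap B_r(z)}\dist(y-z,V_z)=o(r)\quad\text{as }r\to0.
\end{equation}
Suppose that the condition in (F2) fails at $z$ for a sequence of radii $r_j\to0$. Pass to a subsequence satisfying \eqref{sublimit}. Then $(b,V_z)$ is a model. By \eqref{sublimit} and \eqref{close}, it satisfies that condition for large $j$, a contradiction. So $F$ satisfies (F2), and Theorem \ref{thm crit} shows that $a$ is well posed.
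\end{proof}

\begin{thebibliography}{99}

\bibitem{BP87}\textsc{Bass R.F., Pardoux \'E.}: Uniqueness for diffusions with piecewise constant coefficients, \textit{Probab. Theory Related Fields} \textbf{76} (1987), 557--572.

\bibitem{Ca89}\textsc{Caffarelli L.A.}: Interior a priori estimates for solutions of fully nonlinear equations, \textit{Ann. of Math. (2)} \textbf{130} (1989), 189--213.

\bibitem{CC}\textsc{Caffarelli L.A., Cabr\'e X.}: ``Fully nonlinear elliptic equations'', American Mathematical Society, Providence, RI, 1995.

\bibitem{CCKS}\textsc{Caffarelli L., Crandall M.G., Kocan M., \'Swi\c{e}ch A.}: On viscosity solutions of fully nonlinear equations with measurable ingredients, \textit{Comm. Pure Appl. Math.} \textbf{49} (1996), 365--397.

\bibitem{CZ61}\textsc{Calder\'on A.P., Zygmund A.}: Local properties of solutions of elliptic partial differential equations, \textit{Studia Math.} \textbf{20} (1961), 171--225.

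\bibitem{CEF}\textsc{Cerutti M.C., Escauriaza L., Fabes E.B.}: Uniqueness for some diffusions with discontinuous coefficients, \textit{Ann. Probab.} \textbf{19} (1991), 525--537.

\bibitem{Ch}\textsc{Cherny A.S.}: On the uniqueness in law and the pathwise uniqueness for stochastic differential equations, \textit{Theory Probab. Appl.} \textbf{46} (2002), 406--419.

\bibitem{CFL}\textsc{Chiarenza F., Frasca M., Longo P.}: $W^{2,p}$-solvability of the Dirichlet problem for nondivergence elliptic equations with VMO coefficients, \textit{Trans. Amer. Math. Soc.} \textbf{336} (1993), 841--853.

\bibitem{DK14}\textsc{Dong H., Kim D.}: On the impossibility of $W_p^2$ estimates for elliptic equations with piecewise constant coefficients, \textit{J. Funct. Anal.} \textbf{267} (2014), 3963--3974.

\bibitem{DKr10}\textsc{Dong H., Krylov N.V.}: Second-order elliptic and parabolic equations with $B(\bR^2,VMO)$ coefficients, \textit{Trans. Amer. Math. Soc.} \textbf{362} (2010), 6477--6494.

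\bibitem{DZ}\textsc{Dong H., Zhang H.}: Conormal problem of higher-order parabolic systems, \textit{arXiv preprint}, January 2014.

\bibitem{vdD}\textsc{van den Dries L.}: ``Tame topology and o-minimal structures'', Cambridge University Press, Cambridge, 1998.

\bibitem{Gao}\textsc{Gao P.}: The martingale problem for a differential operator with piecewise continuous coefficients, in ``Seminar on Stochastic Processes, 1992'', Birkh\"auser, Boston, 1993, 135--141.

\bibitem{KK07}\textsc{Kim D., Krylov N.V.}: Elliptic differential equations with coefficients measurable with respect to one variable and VMO with respect to the others, \textit{SIAM J. Math. Anal.} \textbf{39} (2007), 489--506.

\bibitem{Kry69}\textsc{Krylov N.V.}: On It\^o's stochastic integral equations, \textit{Theory Probab. Appl.} \textbf{14} (1969), 330--336.

\bibitem{Kry73}\textsc{Krylov N.V.}: On the selection of a Markov process from a system of processes and the construction of quasi-diffusion processes, \textit{Math. USSR Izv.} \textbf{7} (1973), 691--709.

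\bibitem{Kry80}\textsc{Krylov N.V.}: ``Controlled diffusion processes'', Springer, New York, 1980.

\bibitem{Kry92}\textsc{Krylov N.V.}: On one-point weak uniqueness for elliptic equations, \textit{Comm. Partial Differential Equations} \textbf{17} (1992), 1759--1784.

\bibitem{Kry04}\textsc{Krylov N.V.}: On weak uniqueness for some diffusions with discontinuous coefficients, \textit{Stochastic Process. Appl.} \textbf{113} (2004), 37--64.

\bibitem{Kry09}\textsc{Krylov N.V.}: Second-order elliptic equations with variably partially VMO coefficients, \textit{J. Funct. Anal.} \textbf{257} (2009), 1695--1712.

\bibitem{KS79}\textsc{Krylov N.V., Safonov M.V.}: An estimate of the probability that a diffusion process hits a set of positive measure, \textit{Soviet Math. Dokl.} \textbf{20} (1979), 253--255.

\bibitem{Lin}\textsc{Lin F.-H.}: Second derivative $L^p$-estimates for elliptic equations of nondivergent type, \textit{Proc. Amer. Math. Soc.} \textbf{96} (1986), 447--451.

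\bibitem{Na97}\textsc{Nadirashvili N.}: Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} \textbf{24} (1997), 537--549.

\bibitem{Sa87}\textsc{Safonov M.V.}: Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients, \textit{Math. USSR Sb.} \textbf{60} (1988), 269--281.

\bibitem{Sa94}\textsc{Safonov M.V.}: On a weak uniqueness for some elliptic equations, \textit{Comm. Partial Differential Equations} \textbf{19} (1994), 943--957.

\bibitem{Sa99}\textsc{Safonov M.V.}: Nonuniqueness for second-order elliptic equations with measurable coefficients, \textit{SIAM J. Math. Anal.} \textbf{30} (1999), 879--895.

\bibitem{SV}\textsc{Stroock D.W., Varadhan S.R.S.}: ``Multidimensional diffusion processes'', Springer, Berlin, 1979.

\end{thebibliography}

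\end{document}
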